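\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Failure of generic regularity]{Anisotropic least gradient problem: failure of generic regularity}
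\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth uniformly elliptic norm on $\R^N$, for a large $N$, and a minimal set for this norm whose singularities cannot be perturbed away: every nearby minimal set, for every nearby integrand, is singular. Thus generic regularity is false for hypersurfaces minimizing elliptic parametric integrals. In particular, there is an open set of boundary data on a ball for which a whole interval of level sets of the solution to the least gradient problem is singular. The norm can be taken $C^2$-close to the Euclidean one.
\end{abstract}

\maketitle

\section{Introduction}

The anisotropic least gradient problem, studied for instance in \cite{JMN} and \cite{Gor}, is
\begin{equation}\label{lgp}
\min\Big\{\int_\Omega \psi(Z,Du):\quad u\in BV(\Omega),\quad u|_{\partial\Omega}=f\Big\},
\end{equation}
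where $\Omega\subset\R^N$ and $\psi(Z,\cdot)$ is a norm for every $Z\in\Omega$. Superlevel sets of a solution minimize the $\psi$-perimeter, and the regularity theory for \eqref{lgp} is largely the regularity theory of these sets. For example, the structure theorem of G\'orny \cite{Gor} is proved for the Euclidean norm and $N\le 7$, where their boundaries are smooth, and the anisotropic results of the same paper describe minimal sets in the plane.

In higher dimensions minimal sets have singularities. They appear for $N=8$ in the Euclidean case \cite{BDG}, and for $N=4$ for smooth uniformly elliptic norms \cite{Mor}. The basic question is whether they are accidental. Does a small change of the boundary data, or of the integrand, remove them? Is almost every level set of a solution with smooth data a smooth hypersurface?

For the area functional this is the generic regularity problem. Singularities can be perturbed away for $N=8$ by Hardt and Simon \cite{HS} and Smale \cite{Sma}, for $N=9,10$ by Chodosh, Mantoulidis and Schulze \cite{CMS}, and for $N=11$ by the same authors and Wang \cite{CMSW}. Very wild singular sets occur for special metrics \cite{Sim}, \cite{Liu2}, but they are not known to persist. Persistent singularities exist in higher codimension \cite{Liu1}, where they can be forced by topology. In codimension one there is no such obstruction, and we know of no earlier persistent singularity for any elliptic integrand.

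Our main result shows that for elliptic integrands the answer is negative. It is proved at the end of Section \ref{s:sets}. Derivatives are measured in operator norms.

\begin{theorem}\label{t:main}
For every $\e_0>0$ there exist a dimension $N$, a smooth elliptic norm $\phi$ on $\R^N$ with $\|\phi-1\|_{C^2(S^{N-1})}\le\e_0$, a set $E_*$ which is $\phi$-minimal in $B_2$, and $\e_1>0$ with the following property. Suppose that $\psi$ is an elliptic integrand, that $E$ is $\psi$-minimal in $B_1$, and that
\[
\|\psi-\phi\|_{C^3(B_1\times S^{N-1})}\le\e_1,\qquad |(E\triangle E_*)\cap B_1|\le\e_1 .
\]
Then $\partial E$ has a singular point in $B_{1/2}$.
\end{theorem}

The perturbations need not have any rotational symmetry, and $\psi$ may depend on the point. For the least gradient problem we obtain the following consequence.

\begin{theorem}\label{t:lgp}
Let $N$ and $\phi$ be as above and let $\Omega=B_1$. There are $\e_2>0$ and a nonempty open set $\mathcal O\subset L^1(\partial\Omega)$ such that, whenever $f\in\mathcal O$, $\|\psi-\phi\|_{C^3}\le\e_2$ and $u$ solves \eqref{lgp}, the set $\partial\{u>t\}$ has a singular point in $B_{1/2}$ for every $t\in[\frac13,\frac23]$.
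\end{theorem}

The set $\mathcal O$ contains smooth functions, and for continuous $f$ a solution exists by \cite[Theorem 1.1]{JMN}. Since the conclusion is open in $\psi$, it also holds for some real-analytic norms. The dimension $N$ is very large and depends on $\e_0$, and $\phi$ is not $C^3$-close to the Euclidean norm. The theorems do not decide the problem for the area functional, or for general norms in low dimensions.

Let us describe the proof. Along a sequence of shrinking balls our sets stay close to a cylinder over a Simons cone. For graphs over such a cylinder of large dimension, the Euler--Lagrange equation is nearly parabolic, with the logarithm of the scale as time, and the norm contributes an almost arbitrary first order term. We choose this term so that in every period of time one saddle point of the solution is replaced by a great many saddle points with closely spaced critical values. A perturbation which would normally remove the singularity shifts all these values. It then only changes which of the saddle points carries the singularity to the next scale.

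The equation has to be autonomous, so in Section \ref{s:clock} we build a stable periodic solution which serves as a clock. Section \ref{s:saddle} contains the multiplication of saddle points, and Section \ref{s:auto} shows that the clock can trigger it. In Section \ref{s:sets} we return to minimal sets.

Several ideas come from elsewhere. The arrangement of critical values goes back to Whitney \cite{Whi}, and its robustness is of the kind found in the blenders of Bonatti and D\'iaz \cite{BD}. Gradient nonlinearities were used to create dynamics in scalar parabolic equations by Pol\'a\v cik \cite{Pol}. Passing from elliptic to parabolic equations by increasing the dimension is familiar from \cite[Section 6]{Per}. Integrands are designed to fit prescribed surfaces in \cite{Mor} and \cite{MY}, and barriers control graphs over cylinders in \cite{Sze}.

\section{Preliminaries}

\subsection{Anisotropic minimal sets}

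An \emph{elliptic integrand} is a function $\psi(Z,\xi)$ which is a norm in $\xi$, is of class $C^3$ for $\xi\ne0$, and has $D^2_\xi\psi$ uniformly positive definite on $\xi^\perp$ for $|\xi|=1$. If it does not depend on $Z$, we call it an elliptic norm. A set $E$ is \emph{$\psi$-minimal} in an open set if it minimizes $P_\psi(E)=\int\psi(Z,D\chi_E)$ under compactly supported changes. A point of $\partial E$ is singular if $\partial E$ is not a $C^1$ hypersurface near it.

Minimal sets satisfy the usual density estimates. We therefore take them to be open, and their $L^1$ convergence implies local Hausdorff convergence of the boundaries. We use two regularity results.

\begin{theorem}\label{t:reg}
\textup{(a)} \textup{(\cite{SSA})} The singular set of a $\psi$-minimal set is closed and $\mathcal H^{N-2}$-null.

\textup{(b)} \textup{(\cite{Fig})} If in a small ball a $\psi$-minimal set is sufficiently close in measure to a half-space, then in a smaller ball its boundary is a $C^{1,\alpha}$ graph with small gradient. The constants depend only on $N$, the ellipticity and the $C^2$ norm of $\psi$.
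\end{theorem}

The next lemma is the standard sub-calibration argument; compare \cite{DP}.

\begin{lemma}\label{l:comp}
Let $D$ be a bounded Lipschitz domain and $G=E\cap D\cap\{v>t\}$. Assume that near $\overline G$ the function $v$ is smooth, $\nabla v\ne0$ and $\dv\psi_\xi(Z,\nabla v)>0$. Then $|G|=0$ in each of the following cases:

\textup{(a)} $E$ is $\psi$-minimal in $D$ and $G\subset\subset D$;

\textup{(b)} $E$ minimizes $P_\psi$ among the sets equal to $E$ outside $D$, and the outer trace of $\chi_E$ vanishes on $\partial D\cap\{v>t\}$.
\end{lemma}

\begin{proof}
Suppose $|G|>0$. After a slight increase of $t$, the set $\{v=t\}$ carries no perimeter of $E$ or $D$. The divergence theorem gives $0<\int_G\dv\psi_\xi(Z,\nabla v)\le P_\psi(E)-P_\psi(E\setminus G)$, which contradicts minimality.
\end{proof}

\subsection{The parabolic model}

Let $\mu=1+\e$ with $\e>0$ small. Let
\[
\Sigma=\{\omega=(\omega_1,\omega_2)\in\R^m\times\R^m:\ |\omega_1|^2=|\omega_2|^2=\tfrac12\},\qquad M=2m-2,\qquad \cD=\frac{\mu}{M}\Delta_\Sigma ,
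\]
and give $\Sigma$ the uniform probability measure. The eigenvalues of $-\cD$ are $0$, $\mu$ and numbers not smaller than $2\mu$. The eigenfunctions for $\mu$ are the linear functions $\ell(\omega)$. By \cite{MW},
\begin{equation}\label{hyper}
\|e^{\tau\cD}\|_{L^2(\Sigma)\to L^r(\Sigma)}\le1\qquad\text{for } r\le 1+e^{2\tau}.
\end{equation}
These facts do not depend on $m$. \emph{All constants in Sections \ref{s:clock}--\ref{s:auto} are independent of $m$.}

We write $X=(x,y)\in\R^2\times\R^k=\R^K$ and $\jb{x}=(1+|x|^2)^{1/2}$. The symbol $\nabla$ does not include derivatives on $\Sigma$. For $F=F(\omega,X,\tau)$ the model equation is
\begin{equation}\label{model}
F_\tau=\cA F+H(q_F,\nabla F),\qquad q_F=F-X\cdot\nabla F-F_\tau,
\end{equation}
where, with a small parameter $\nu>0$,
\[
\cA=\cD+\Delta_x+\nu^2\Delta_y-X\cdot\nabla+1+\mu .
\]
A \emph{descendant} of $F$ is a function of the form
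\begin{equation}\label{desc}
F'(\omega,X,\tau)=F(\omega,X+e^\tau a,\tau+T')-e^\tau\ell(\omega),
\end{equation}
where $a\in\R^K$, $T'>0$ and $\ell$ is linear. This operation preserves \eqref{model}. It will correspond to a translation and a dilation of a minimal set.

\subsection{Hamilton--Jacobi equations}

For $G\in C_c^\infty((0,1)\times\R^k)$, let $\cS[G]$ be the time one map for viscosity solutions of $g_\sigma=G(\sigma,\nabla g)$ on $\R^k$. We recall from \cite{CL} that $|\cS[G]g-g|\le\sup|G|$, that the comparison principle holds on cones of slope $\sup|\nabla_pG|$, and that vanishing viscosity approximations converge locally uniformly.

\section{A periodic solution}\label{s:clock}

In this section the only space variable is $x\in\R^2$, and $\gamma$ is the standard Gaussian measure. We consider the equation
\begin{equation}\label{clock}
c_\tau=\Delta c-x\cdot\nabla c+(2+\e)c+\e H_0(\nabla c)
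\end{equation}
and, given a solution, the operator $\cM=\Delta_x+(\e\nabla H_0(\nabla c)-x)\cdot\nabla_x$.

\begin{proposition}\label{p:clock}
For every $\lambda_0$ there are $\lambda_*>\lambda_0$ and an even, real-analytic Schwartz function $H_0$ with the following property. For small $\e$, equation \eqref{clock} has a $T$-periodic solution $c$, even in $x$, such that $e^{\e T}\to\lambda_*$ as $\e\to0$, and:

\textup{(a)} The period map of $h_\tau=\cM h$ on $L^2(\gamma)$ has the eigenvalues $1$, $e^{-\mu T}$, $e^{-\mu T}$, $e^{-(1+\mu)T}$, with eigenfunctions $1$, $\partial_1c$, $\partial_2c$, $c_\tau$. On an invariant complement its spectral radius is less than $e^{-(1+\mu)T}$.

\textup{(b)} Each $\nabla c(\cdot,\tau)$ is a diffeomorphism of $\R^2$. All derivatives of $c$ grow at most polynomially, and $|c|+|\nabla c|+|D^2c|\le C\jb{x}^3$.
\end{proposition}

\begin{proof}
1. We first choose $H_0$, even in each variable, by looking at the following equation for symmetric matrices:
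\begin{equation}\label{ode}
\dot Q=V(Q):=Q+\int D_x^2\big[H_0(Qx)\big]\,d\gamma .
\end{equation}
Diagonal matrices form an invariant set. On it put $J=Q_1+Q_2+\int H_0(Qx)\,d\gamma$. Gaussian integration by parts shows that $\dot Q_i=Q_i\partial_iJ$. It also shows that along a diagonal orbit the linearized equation for the off-diagonal entry $P_{12}$ of $Q^{-1}$ decouples and reads
\[
\dot P_{12}=\big(-1+(Q_1+Q_2)\,\partial_1\partial_2J\big)P_{12}.
\]
Substitute $Q_1=(10+v_1)^2/4$ and $Q_2=-(10+v_2)^2/4$, where $|v|\le5$. The diagonal system becomes $\dot v_1=J_{v_1}$, $\dot v_2=-J_{v_2}$. For
\[
J=b\,(v_1v_2+v_1^2/2-v_1^4/12)
\]
this is the van der Pol system run at speed $b$. It has a hyperbolic attracting cycle in $\{|v|<5\}$. For small $b>0$ the period exceeds $\log\lambda_0$, and $P_{12}$ decays as well.

These properties survive $C^2$-small changes of $J$. The monomial $H_0=p_1^{2i}p_2^{2j}$ contributes to $J$ a positive multiple of $Q_1^{2i}Q_2^{2j}$. Hence they are achieved by a polynomial, and then by that polynomial multiplied by $e^{-b'|p|^2}$ with small $b'>0$. This is our $H_0$, and $\log\lambda_*$ is the period of the resulting cycle of \eqref{ode}.

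2. Consider functions even in each variable, modulo constants. Write $c=\frac12Qx\cdot x+c^\perp$, where $c^\perp$ contains the Hermite polynomials of degree at least $4$. On them $\Delta-x\cdot\nabla+2\le-2$. As $H_0$ is bounded, the condition $\|c^\perp\|_{H^1(\gamma)}\le C\e$ is preserved by \eqref{clock} for a suitable $C$. Under this condition
\[
Q_\tau=\e\big(V(Q)+O(\e)\big).
\]
Take the product of this ball with a short segment transversal to the cycle. For small $\e$ the first return map sends this convex set into itself. It is continuous, and it is compact by parabolic smoothing. Schauder's theorem gives a periodic orbit, and in the time $\e\tau$ its matrix $Q$ converges in $C^1$ to the cycle. The mean of $c$ satisfies a linear equation with coefficient $2+\e$ and periodic forcing, and we take its periodic solution.

3. The period map in (a) is compact and preserves parity under $x\mapsto-x$. Differentiating \eqref{clock} gives the stated eigenfunctions.

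Let $h$ be an even solution of $h_\tau=(\cM+2+\e)h$, taken modulo constants. By Duhamel's formula, $\|h^\perp(\tau)\|_{H^1}\le C(\tau^{-1/2}e^{-\tau}+\e)\|h(0)\|_{L^2}$ for $\tau\le T$. Therefore the quadratic part of $h$ follows the linearization of \eqref{ode} in the time $\e\tau$, with an error $o(1)\|h(0)\|$. So the period map converges in norm to the monodromy of the cycle composed with the projection onto quadratic forms. It follows that it has one simple eigenvalue near $1$, and the rest of its spectrum lies inside the unit disc. The simple eigenvalue equals $1$, because $c_\tau$ is periodic.

Let now $h$ be an odd solution of $h_\tau=\cM h$. Write $h=a(\tau)\cdot\nabla c+h^\perp$ with $h^\perp$ orthogonal to linear functions. Then $h^\perp_\tau=\cM h^\perp+a'(\tau)\cdot\nabla c$ for some vector $a'$, and orthogonality gives $|a'|\le C\e\|\nabla h^\perp\|$. Hence
\[
\tfrac12\tfrac{d}{d\tau}\|h^\perp\|^2\le-(1-C\e)\|\nabla h^\perp\|^2\le-(3-C\e)\|h^\perp\|^2 .
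\]
This proves (a).

4. Let $P_s$ be the semigroup of $\Delta-x\cdot\nabla$. For a given $x$ put $s=1+\log\jb{x}$. We have
\[
c(\tau)=e^{(2+\e)s}P_sc(\tau-s)+\e\int_0^se^{(2+\e)t}P_t\big[H_0(\nabla c(\tau-t))\big]\,dt .
\]
Since $|e^{-s}x|\le1$, Mehler's formula and Step 2 give
\[
\nabla c(x,\tau)=e^{\e s}\big(Q(\tau-s)x+O(\e\jb{x})\big).
\]
Thus $\nabla c$ is proper and grows at least linearly. Interior estimates give polynomial bounds on all derivatives, so $H_0(\nabla c)$ is bounded in the Schwartz class, uniformly in $\tau$ and $\e$. The Hessian of the integral term is then at most $C\e\int_0^se^{\e t}\jb{e^{-t}x}^{-1}dt\le C\e e^{\e s}$. Consequently $D^2c=e^{\e s}(Q(\tau-s)+O(\e))$ is invertible. A proper local diffeomorphism of $\R^2$ is a diffeomorphism.
\end{proof}

By (b) we may define $\mathbf q(\pi,\tau)$, $\pi\in\R^2$, by $\mathbf q(\nabla c(x,\tau),\tau)=q_c(x,\tau)$. We shall recognize the moment $\tau=1$ by the equality $q_c=\mathbf q(\nabla c,1)$. By periodicity this equality also holds at other times. The next result says that it then holds only along curves.

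\begin{proposition}\label{p:read}
After a shift of time, the set $O$ of those $\pi$ which satisfy the following two conditions is open, symmetric and of full measure:

\textup{(i)} $\mathbf q_\tau(\pi,1)\ne0$;

\textup{(ii)} if $\mathbf q(\pi,\tau)=\mathbf q(\pi,1)$ and $\tau\notin1+T\mathbb Z$, then $\nabla_\pi\mathbf q(\pi,\tau)\ne\nabla_\pi\mathbf q(\pi,1)$.
\end{proposition}

\begin{proof}
Solutions of \eqref{clock} are analytic in $x$ by \cite{Fri}, so $\mathbf q$ and $\mathbf q_\tau$ are analytic in $\pi$. Apply Step 3 above to the periodic solution $c_\tau$. It shows that, modulo constants, $\e^{-1}c_\tau-\frac12V(Q)x\cdot x$ tends to zero in $L^2(\gamma)$, hence locally with all derivatives. By evenness, at $x=0$ we have
\[
D^2_\pi\mathbf q(0,\tau)=-(D^2c)^{-1}(D^2c+D^2c_\tau)(D^2c)^{-1}.
\]
In the time $\e\tau$ this loop is therefore $C^1$-close to the embedded loop $-Q^{-1}$. So the functions $\mathbf q(\cdot,\tau)$, $\tau\in\R/T\mathbb Z$, are pairwise different, and no $\mathbf q_\tau(\cdot,\tau)$ vanishes identically. In particular (i) holds a.e., for any origin of time.

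By the theorems of Sard and Fubini we can choose the origin so that, for a.e. $\pi$, the number $\mathbf q(\pi,1)$ is a regular value of $\mathbf q(\pi,\cdot)$. The regular solutions of $\mathbf q(\pi,\tau)=\mathbf q(\pi,1)$ lie on countably many smooth graphs $\tau=\tau_i(\pi)$. On such a graph (ii) can fail only where $\nabla\tau_i=0$. If it failed on a set of positive measure, all derivatives of $\tau_i$ would vanish at a density point $\pi_0$ of that set. The analytic function $\mathbf q(\cdot,\tau_i(\pi_0))-\mathbf q(\cdot,1)$ would then vanish to infinite order at $\pi_0$, which is impossible. Openness follows from (i) and the compactness of $\R/T\mathbb Z$.
\end{proof}

\section{Multiplication of saddle points}\label{s:saddle}

Let $k$ be even and identify $\R^k$ with $\mathbb C^{k/2}$. For $z\in\mathbb C$ let $S_z$ be the symmetric matrix of the form $\operatorname{Re}(z\sum y_j^2)$, so that $S_z^2=|z|^2I$. Put $S=S_1$ and $g_0(y)=\frac12Sy\cdot y$. The function $g_0$ is harmonic.

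The first lemma produces many saddle points as an average of four functions, each of which has only one.

\begin{lemma}\label{l:imp}
There is an absolute constant $\lambda_0\ge32^3$ with the following property. Let $\lambda\ge\lambda_0$, and let $t_i\in[-2/\lambda,2/\lambda]$ for $1\le i\le2^{k-2}$. Then there are points $y_i\in\overline B_1$ and functions $G_1,\dots,G_4\in C_c^\infty((0,1)\times\R^k)$ such that:

\textup{(a)} $G_\alpha$ is even in $p$, $\sum_\alpha G_\alpha=0$, and $|\nabla_pG_\alpha|\le R_0$, where $R_0$ is locally bounded in $\lambda$ and independent of $k$;

\textup{(b)} the solution $g_\alpha$ of $g_\sigma=G_\alpha(\sigma,\nabla g)$, $g(0)=g_0$, is smooth and has bounded Hessian;

\textup{(c)} on $B_{1/20}(y_i)$ each $g_\alpha(1)$ is a quadratic polynomial, $|\nabla g_\alpha(1)|+|D^2g_\alpha(1)|\le4\lambda^{-2/3}$, and
\[
\tfrac14\textstyle\sum_\alpha g_\alpha(1,y)=\lambda^{-1}g_0(y-y_i)+t_i .
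\]
\end{lemma}

\begin{proof}
1. Take a maximal family $y_i\in\overline B_1$ for which the points $\pm y_i$ are $\frac12$-separated. Then $|y_i|\ge\frac14$, and the balls $B_{1/2}(\pm y_i)$ and $B_{1/4}$ cover $\overline B_1$. So there are at least $2^{k-2}$ points, and we keep that many.

Let $\Lambda=\lambda^{2/3}$ and $(n_1,\dots,n_4)=(1,-1,10,-10)$. Note that $\sum_\alpha(1+n_\alpha\Lambda)^{-1}=O(\Lambda^{-2})$. Radial cutoffs give an even function $\varphi$, supported in the balls $B_{1/10}(\pm y_i)$, with
\[
\varphi=4\lambda^{-1}g_0(\cdot-y_i)+4t_i-\sum_\alpha\frac{g_0}{1+n_\alpha\Lambda}\qquad\text{on }B_{1/20}(y_i)
\]
and $\|\varphi\|_{C^2}\le C/\lambda$, where $C$ is absolute. The gradient of $g_0/(1+\Lambda)+\varphi$ is therefore a diffeomorphism. The Legendre transform of this function has the form $(1+\Lambda)g_0+\varphi^\flat$. Here $\varphi^\flat$ is even, $|D^2\varphi^\flat|\le C\Lambda^2/\lambda\le\Lambda/2$, and $\varphi^\flat$ is supported in $\{0.15\le(1+\Lambda)|p|\le1.1\}$.

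2. Let $z(\sigma)$, $0\le\sigma\le1$, be a smooth path from $0$ to $\Lambda$ whose interior lies in the upper half-plane. Let $\chi$ be a radial cutoff equal to $1$ on $B_1$, with $|p||\nabla\chi|+|p|^2|D^2\chi|$ small. Consider the path of even functions
\[
W_\alpha(\sigma,p)=g_0(p)+\tfrac12n_\alpha S_{z(\sigma\chi(p))}\,p\cdot p .
\]
Continue it by gradually adding $\varphi^\flat$ to $W_1$ and $-\varphi^\flat$ to $W_3$. Reparametrize the whole path smoothly by $\sigma\in[0,1]$, making it constant near the ends.

Since $1+n_\alpha z(\sigma)\ne0$, the Hessians of $W_\alpha$ are invertible. Also $W_\alpha=g_0$ for large $p$, so $\nabla W_\alpha(\sigma)$ is a diffeomorphism. Let $g_\alpha(\sigma)$ be the Legendre transform of $W_\alpha(\sigma)$ and let $G_\alpha=-\partial_\sigma W_\alpha$. Then (b) holds, and (a) holds because $\sum_\alpha W_\alpha=4g_0$.

On $B_{1.05}$ we have $g_1(1)=g_0/(1+\Lambda)+\varphi$, and $g_\alpha(1)=g_0/(1+n_\alpha\Lambda)$ for $\alpha\ge2$. For $\alpha=3$ this is because the relevant gradients are too short to meet the support of $\varphi^\flat$. This gives (c).
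\end{proof}

We now fix parameters. Take $H_0$ from Proposition \ref{p:clock} and put
\[
\lambda=e^{\e T},\qquad \Gamma=e^{(1+\mu)T}=\lambda e^{2T},\qquad R=R_0+3 .
\]
As $\e\to0$, the numbers $\lambda$ and $R$ stay bounded and $T\to\infty$. Fix $\e$ so small that $\e|\nabla H_0|\le1$ and $e^{1-T}R\le\frac1{40}$. Fix an even $k$ with $2^{k-2}\ge4\Gamma+2$, and choose the $t_i$ to be $(\lambda\Gamma)^{-1}$-dense in $[-2/\lambda,2/\lambda]$.

For $d\ge K+10$ and $\nu\le1/d$ we set
\[
\varrho(X)=(1+|x/d|^2+|y|^2)^{1/2},\qquad w=\varrho^{-d},\qquad \sX=L^2(\Sigma\times\R^K,w^2).
\]

\begin{lemma}\label{l:tail}
We can fix $d$ so that the following holds. Let $g_\tau=\cA g+b\cdot\nabla_xg$ with $|b|\le1$, and let $|\tau-T|\le1$, $|a|\le e^T$. Then
\[
\|\chi_{\{\varrho\ge e^T\}}\,g(\cdot+a,\tau)\|_\sX\le\tfrac1{100}\|g(0)\|_\sX .
\]
\end{lemma}

\begin{proof}
We have $|\nabla_x\log w|^2+\nu^2|\nabla_y\log w|^2\le1$. The energy estimate in the variable $e^{-\tau}X$ gives $\|w(e^{-\tau}\cdot)g(\tau)\|_{L^2}\le e^{C\tau}\|g(0)\|_\sX$, with $C$ independent of $d$. If $\varrho(X)\ge e^T$, then $w(X)\le(7e^{-T})^dw(e^{-\tau}(X+a))$.
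\end{proof}

Let $\cL=\cA+\e\nabla H_0(\nabla c)\cdot\nabla_x$. Denote by $\cU_{s,\tau}$ the propagator of $\cL$, and by $U_{s,\tau}$ the Markov propagator of $\cD+\cM$ on $\sZ=L^2(\Sigma)\otimes L^2(\gamma)$. Regarding $g$ as a $\sZ$-valued function of $y$, we have
\begin{equation}\label{prop}
(\cU_{s,\tau}g)(y)=e^{(1+\mu)(\tau-s)}\,U_{s,\tau}(\mathsf k*g)(e^{s-\tau}y),
\end{equation}
where $\mathsf k$ is a centred Gaussian kernel of variance at most $\nu^2$. Moreover $U_{0,1}$ is bounded from $L^2$ to $L^4$. This follows from \eqref{hyper}, Nelson's theorem \cite{Nel}, and Girsanov's formula for the bounded drift.

By Proposition \ref{p:clock}(a) and the inequality $2\mu>1+\mu$, the operator $U=U_{1,1+T}$ has an invariant splitting
\[
\sZ=\R1\oplus\sZ_0\oplus\sZ_s ,
\]
where $\sZ_0$ is spanned by the functions $\ell(\omega)$, $\partial_1c(1)$, $\partial_2c(1)$, $c_\tau(1)$. Renorm the factor $L^2(\gamma)$ by an adapted Hilbert norm. Then the splitting is orthogonal, and for some $\theta_0\in(\frac34,1)$
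\begin{equation}\label{gap}
\|U\|\le1,\qquad \|U|_{\sZ_0\oplus\sZ_s}\|\le e^{-\mu T},\qquad \|U|_{\sZ_s}\|\le\theta_0/\Gamma .
\end{equation}
Let $\Pi'$ and $\Pi_s$ be the projections onto $\sZ_0\oplus\sZ_s$ and $\sZ_s$. For a $\sZ$-valued function $h(y)$ and a large constant $B$ put
\[
[h]=\|\Pi_sh(0)\|+\|\Pi'\nabla h(0)\|+B\sup_{B_1}\|D^2h\| .
\]
Let $\bar g_t=e^{-\e}g_0+e^{-1-\mu}t$, so that $\cU_{0,1}\bar g_t=g_0+t$. Let $\varkappa$ be a large fixed power of $\nu$.

\begin{definition}
For $\theta\le1$, the set $\cB(\theta)$ consists of those $g\in\sX$ which satisfy, for some $|t|\le1/\lambda$,
\[
\|g\|_\sX\le\theta C_*,\qquad \|g-\bar g_t\|_{L^2(B_R;\sZ)}\le\theta\varkappa^{3/4},\qquad [\cU_{0,1}(g-\bar g_t)]\le\theta\varkappa .
\]
\end{definition}

The ideal evolution over one period is linear except at $\tau=1$:
\[
\cR=\cU_{1,T}\,\cI\,\cU_{0,1},\qquad \cI=\tfrac14\textstyle\sum_\alpha\cS[G_\alpha].
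\]
Here $\cI$ acts in $y$, for each $(\omega,x)$ separately.

\begin{proposition}\label{p:ideal}
The constants $C_*,B,\nu,\varkappa$ and $\theta_1<1$ can be fixed so that $\bar g_0\in\cB(\theta_1)$ and the following holds. For every $g\in\cB(1)$ there are $a\in\R^k$ with $|a|\le2e^{T-1}$ and a function
\[
z=\ell(\omega)+a'\cdot\nabla c(0)+\tau'c_\tau(0),\qquad \|\ell\|_{L^2}+|a'|+|\tau'|\le1,
\]
such that $(\cR g)(\cdot+a)-z\in\cB(\theta_1)$, and this function has norm at most $C_*/4$ in $\sX$.
\end{proposition}

\begin{proof}
In this proof $C$ does not depend on $\nu$, and $O(\nu^\infty)$ is smaller than every power of $\nu$.

1. The difference $\cR g-\cU_{0,T}g$ is pointwise bounded by $C$. On $\{\varrho\ge e^T\}$, Lemma \ref{l:tail} bounds the norm of $\cU_{0,T}g(\cdot+a)$ by $C_*/100$. On $\{\varrho\le e^T\}$, by \eqref{prop}, this function depends only on the values of $g$ for $|y|\le3$, up to an error $O(\nu^\infty)C_*$. So the norm in the statement is at most $C+C_*/50$, where $C$ does not depend on $C_*$. We fix $C_*$ large.

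2. Let $h=\cU_{0,1}(g-\bar g_t)$. By \eqref{prop} and the $L^2\to L^4$ bound, the function $\|h(\omega,x,\cdot)\|_{C^2(B_R)}$ has $L^4$ norm at most $\nu^{-C}\varkappa^{3/4}$. The function
\[
g_\alpha(\sigma,y)+h\big(S\nabla g_\alpha(\sigma,y)\big)
\]
solves $g_\sigma=G_\alpha(\sigma,\nabla g)$ up to an error $C|\nabla h|^2$, because $\nabla g_\alpha$ is constant along characteristics. Comparison on cones gives
\begin{equation}\label{lin}
\cI(g_0+t+h)=t+\tfrac14\textstyle\sum_\alpha\big(g_\alpha(1)+h\circ S\nabla g_\alpha(1)\big)+O(\nu^{-C}\varkappa^{3/2})
\end{equation}
in $L^\infty(B_2;\sZ)$. We call errors $O(\nu^{-C}\varkappa^{3/2})$ negligible. They are $o(\varkappa)$ once $\varkappa$ is a sufficiently high power of $\nu$.

3. Write $h=t'+Sa_0\cdot y+z_0+h^0$, where $t'\in\R$, $a_0\in\R^k$, $z_0\in\sZ_0$, $h^0(0)=\Pi_sh(0)$ and $\nabla h^0(0)=\Pi'\nabla h(0)$. The first three terms are $O(\nu^{-C}\varkappa^{3/4})$, and $\|h^0\|_{C^2(B_1;\sZ)}\le C\varkappa$. Since $|t+t'|\le2/\lambda$, \emph{we can choose $i$ so that}
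\[
t^{\rm new}:=\Gamma(t+t'+t_i)\in[-1/\lambda,1/\lambda].
\]
By Lemma \ref{l:imp}(c), on $B_{1/20}(y_i)$ the function \eqref{lin} equals, up to a negligible error,
\[
\lambda^{-1}g_0(y-y_i+a_0)+\Gamma^{-1}t^{\rm new}+z_0+\tilde h,\qquad \tilde h=\tfrac14\textstyle\sum_\alpha h^0\circ S\nabla g_\alpha(1).
\]
Extend $\tilde h$ by zero outside this ball. Put $a=e^{T-1}(y_i-a_0)$ and $z=\cU_{1,T}z_0$. As $e^{1-T}R\le\frac1{40}$, the exterior of the ball contributes only $O(\nu^\infty)$, and on $B_R$ we get
\begin{equation}\label{new}
(\cR g)(\cdot+a)-z-\bar g_{t^{\rm new}}=(\cU_{1,T}\tilde h)(\cdot+a)+\text{negligible}.
\end{equation}
This is $O(\varkappa)$, which gives the second condition in the definition of $\cB(\theta_1)$.

4. On $B_{1/20}(y_i)$ the maps $S\nabla g_\alpha(1)$ are affine, take values in $B_1$, and are $4\lambda^{-2/3}$-Lipschitz. Their average is $\lambda^{-1}(y-y_i)$. With $\Theta=\sup_{B_1}\|D^2h\|$ we obtain
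\[
\tilde h=h^0(0)+\lambda^{-1}\nabla h^0(0)\cdot(y-y_i)+r,\qquad \|r\|_{C^1}\le C\Theta,\quad \|D^2r\|\le16\lambda^{-4/3}\Theta .
\]
Up to negligible terms, $\cU_{0,1}$ maps \eqref{new} to $h^\sharp(y)=\Gamma U(\mathsf k*\tilde h)(y_i+e^{-T}y)$. By \eqref{gap},
\[
[h^\sharp]\le\theta_0\|h^0(0)\|+\lambda^{-1}\|\nabla h^0(0)\|+(C+16\lambda^{-1/3}B)\Theta+O(\nu^\infty).
\]
Here $C$ does not depend on $B$, and $16\lambda^{-1/3}\le\frac12$. For $B=4C$ the right-hand side is at most $\theta_0\varkappa+O(\nu^\infty)$. It remains to take $\theta_1\in(\theta_0,1)$ and $\nu$ small.
\end{proof}

\section{The autonomous equation}\label{s:auto}

We now realize $\cR$ by an equation of the form \eqref{model}. The four Hamiltonians will act for a short time on finely interlaced strips of the $x$-plane, and diffusion in $x$ will average the results. At the other times when the clock triggers them, they cancel each other.

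Let $\zeta\in C_c^\infty(O;[0,1])$ be even. Let $\vartheta_1,\dots,\vartheta_4:\R\to[0,1]$ be smooth, even and $1$-periodic, with disjoint supports and equal means. For a unit vector $\mathbf e$, a large $j$ and a small $\eta>0$ define
\[
H_1(q,\pi,p)=\frac{\zeta(\pi)}{\eta}\sum_\alpha\vartheta_\alpha(j\,\mathbf e\cdot\pi)\,G_\alpha\Big(\frac{q-\mathbf q(\pi,1)}{\eta\,\mathbf q_\tau(\pi,1)},\,p\Big).
\]
This function is smooth, compactly supported, and even in $(\pi,p)$.

\begin{lemma}\label{l:avg}
For every $\kappa'>0$ one can choose $\zeta,\vartheta_\alpha,\mathbf e,j,\eta$ so that every solution of
\begin{equation}\label{pass}
g_\tau=\cL g+H_1(q_c,\nabla c,\nabla_yg),\qquad \|g(0)\|_\sX\le C_*,
\end{equation}
satisfies $\|g(T)-\cR g(0)\|_\sX\le\kappa'$.
\end{lemma}

\begin{proof}
Fix $\zeta$ and $\vartheta_\alpha$ for now. All limits are taken first as $\eta\to0$ and then as $j\to\infty$. They are uniform in $m$ and $g(0)$ for the following reason. Let $\bar g$ solve $\bar g_\tau=\cL\bar g$ with data bounded in $\sX$. At any later time, the functions $\sup_Xw|D_X^l\bar g|$ and $\sup_Xw|D^l_X\cD\bar g|$ are bounded in $L^2(\Sigma)$ for each $l$. So, outside a set of $\omega$ of small measure, $\bar g(\omega,\cdot)$ lies in a fixed compact subset of $C^2_{loc}$.

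1. Write $\mathsf H(x,\tau,p)=H_1(q_c,\nabla c,p)$. By Proposition \ref{p:read}(i), for $\tau$ near $1$ this function vanishes unless $1\le\tau\le1+2\eta$. At all other times in $[0,T]$, by (ii), $\mathsf H$ and its $p$-derivatives are bounded by $CV$. Here $V(x,\tau)$ is $\eta^{-1}$ times the characteristic function of a $C\eta$-neighbourhood of a compact piece of the curve $\{q_c=\mathbf q(\nabla c,1)\}$. These curves are uniformly smooth.

The kernel of $\cM$ has Gaussian bounds, so $U_{s,\tau}V(\cdot,s)\le C(\tau-s)^{-1/2}$. Hence $|g(\tau)-\cU_{0,\tau}g(0)|\le C$, uniformly in $\eta$ and $j$. In particular it suffices to prove local convergence.

We choose $\mathbf e$ so that, for a.e. $\tau$, it is normal to the curve $\{\mathbf q(\cdot,\tau)=\mathbf q(\cdot,1)\}$ only on a set of zero length. This excludes countably many directions. For such $\tau$, the limit of $\mathsf H(\cdot,\tau,p)$ as $\eta\to0$ is a measure on the curve. Its density is a continuous multiple of $\sum_\alpha\vartheta_\alpha(j\,\mathbf e\cdot\pi)\int G_\alpha(\sigma,p)\,d\sigma$. Since the $\vartheta_\alpha$ have equal means and $\sum G_\alpha=0$, we conclude that
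\begin{equation}\label{weak}
\mathsf H(x,\tau,p(x))\,dx\rightharpoonup0\qquad\text{for every continuous }p(x).
\end{equation}

2. Consider the interval $[0,1]$ or $[1+2\eta,T]$. Let $\bar g$ solve $\bar g_\tau=\cL\bar g$ and agree with $g$ at the left endpoint. We claim that at the right endpoint
\begin{equation}\label{echo}
\sup_y\jb{y}^{-1}|g-\bar g|\to0\qquad\text{in }\sZ .
\end{equation}
Following \cite{Eva}, introduce the bounded corrector
\[
\chi(\tau)=\int^\tau\cU_{s,\tau}\,\mathsf H(\cdot,s,\nabla_y\bar g(s))\,ds ,
\]
where the integral starts at the left endpoint. Fix a later time $\tau$. The times $s\in[\tau-t,\tau]$ contribute $O(\sqrt t)$ to $\chi$ and $\nabla_y\chi$ in $L^2(\Sigma;C_{loc})$, because the $y$-gradient of the source is bounded by $CV|D^2_y\bar g|$. For $s<\tau-t$ the kernel in $X$ is smooth, and the contribution tends to zero by \eqref{weak} and dominated convergence. Thus $\chi(\tau)$ and $\nabla_y\chi(\tau)$ tend to zero in $L^2(\Sigma;C_{loc})$.

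The function $r=g-\bar g-\chi$ satisfies
\[
|r_\tau-\cL r|\le CV|\nabla_yr|+CV\jb{y}\,\mathsf e,\qquad \mathsf e=\sup_y\jb{y}^{-1}\min(1,|\nabla_y\chi|).
\]
By the maximum principle $|r|\le\jb{y}\,v$, where $v(\omega,x,\tau)$ starts from zero and solves
\[
v_\tau=(\cD+\cM)v+C(1+V)v+CV\mathsf e .
\]
The trace inequality on curves gives $\int Vv^2d\gamma\le\epsilon\int|\nabla v|^2d\gamma+C_\epsilon\int v^2d\gamma$ for every $\epsilon>0$. The energy estimate then yields $\|v\|^2_\sZ\le C\int V\mathsf e^2\,d\omega\,d\gamma\,d\tau\to0$. This proves \eqref{echo}.

3. We turn to the interval $[1,1+2\eta]$. Let $\hat g=\cU_{0,1}g(0)$ and
\[
G^x=\zeta(\pi)\textstyle\sum_\alpha\vartheta_\alpha(j\,\mathbf e\cdot\pi)G_\alpha,\qquad \pi=\nabla c(x,1).
\]
Fix $(\omega_0,x_0)$. Let $\tilde g(y,\tau)$ solve
\[
\tilde g_\tau=\cL\tilde g+\eta^{-1}G^{x_0}\big(\tfrac{\tau-1}\eta,\nabla_y\tilde g\big),\qquad \tilde g(1)=\hat g(\omega_0,x_0,\cdot).
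\]
In the time $(\tau-1)/\eta$ this is a vanishing viscosity approximation. So $\tilde g(1+2\eta)$ tends to $\cS[G^{x_0}]\hat g(\omega_0,x_0,\cdot)$ locally uniformly as $\eta\to0$.

The Hamiltonians for $g$ and $\tilde g$ are $C/\eta$-Lipschitz in $p$, and they differ by at most $C_j\eta^{-1}(|x-x_0|+\eta)$. Write $|f|_d=\sup_y\jb{y}^{-d}|f|$. The maximum principle, used as in Step 2, gives
\[
|g-\tilde g|_d(\omega_0,x_0,1+2\eta)\le C\,U_{1,1+2\eta}\big[\,|g(1)-\hat g(\omega_0,x_0,\cdot)|_d\,\big](\omega_0,x_0)+C_j\sqrt\eta
\]
for $x_0$ in a compact set. The right-hand side tends to zero in $L^2$ with respect to $(\omega_0,x_0)$. Indeed, by \eqref{echo} we may replace $g(1)$ by $\hat g$. Then we use the bounds on $\nabla_x\hat g$ and $\cD\hat g$, Sobolev embedding in $y$, and the identity
\[
\iint|f(\omega)-f(\omega_0)|^2e^{t\cD}(\omega_0,d\omega)\,d\omega_0=2\langle f,(1-e^{t\cD})f\rangle .
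\]
Hence $g(1+2\eta)-\cS[G^x]\hat g\to0$ locally in $L^2$.

4. As $j\to\infty$, the functions $\cS[G^x]\hat g$ converge weakly in $X$ to
\[
\cI'\hat g=\int_0^1\cS\Big[\zeta(\nabla c(x,1))\sum_\alpha\vartheta_\alpha(r)G_\alpha\Big]\hat g\,dr .
\]
The linear propagator turns this into strong local convergence. Together with Step 2 we obtain $g(T)\to\cU_{1,T}\cI'\hat g$ in $\sX$.

Finally, let $\zeta=1$ on a large compact subset of $O$, and let each $\vartheta_\alpha$ equal $1$ on almost a quarter of its period. Since $O$ has full measure and $|\cS[G]\hat g-\hat g|\le\sup|G|$, the difference $\cI'\hat g-\cI\hat g$ is then as small in $\sX$ as we wish.
\end{proof}

The next theorem is all that we need from the parabolic part of the paper.

\begin{theorem}\label{t:par}
There exist a smooth, bounded, Lipschitz function $H(q,p)$, even in $p$, with $|H_q|\le\e$, constants $\kappa,C_0>0$, and a smooth function $F_0(X)$ with $|F_0|+|\nabla F_0|+|D^2F_0|\le C_0\jb{X}^3$, such that the following holds. For every $m$ there is a set $\cG\ni F_0$, contained in the ball of radius $C_0$ in $\sX$, such that if
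\[
\dist_\sX(F(0),\cG)\le\kappa,\qquad \|F_\tau-\cA F-H(q_F,\nabla F)\|_{L^2(0,T+1;\sX)}\le\kappa ,
\]
then $F$ has a descendant \eqref{desc} with $|T'-T|\le1$, $|a|+\|\ell\|_{L^2}\le C_0$, and
\[
F'(0)\in\cG,\qquad \|F'(\tau)\|_\sX\le C_0\quad\text{for }-1\le\tau\le0 .
\]
\end{theorem}

\begin{proof}
1. Fix $\theta_2\in(\theta_1,1)$, and take $H_1$ from Lemma \ref{l:avg} with a small $\kappa'$. For small $\beta>0$ put
\[
H(q,p_x,p_y)=\e H_0(p_x)+\beta H_1(q,p_x,p_y/\beta),\qquad \cG=c(0)+\beta\cB(\theta_2),
\]
and $F_0=c(0)+\beta\bar g_0$. The conditions defining $\cB(\theta)$ involve continuous seminorms on $\sX$. So we can choose $\kappa\le\beta^2$ such that the $\kappa$-neighbourhood of $\cG$ lies in $c(0)+\beta\cB(1)$. Below, $C$ does not depend on $\beta$.

The function $g=(F-c)/\beta$ has $g(0)\in\cB(1)$ and satisfies
\[
g_\tau=\cA g+\mathsf N(\nabla_xg)+H_1(q_c+\beta q_g,\nabla c+\beta\nabla_xg,\nabla_yg)+O(\beta),
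\]
where $\mathsf N(p)=\e\beta^{-1}(H_0(\nabla c+p\beta)-H_0(\nabla c))$ is $1$-Lipschitz. In the variable $e^{-\tau}X$, the quantity $g-q_g$ is the time derivative of $g$. The usual energy estimates therefore bound $g$ in $L^\infty(\sX)$, and $\nabla g$ and $\sqrt\tau\,q_g$ in $L^2(\sX)$. As $H_1$ is bounded and Lipschitz, we may replace the term with $H_1$ by $H_1(q_c,\nabla c,\nabla_yg)$. The error is $o(1)$ in $L^2(\sX)$ as $\beta\to0$.

2. Let $g^0$ solve \eqref{pass} with $g^0(0)=g(0)$. We have
\[
|\mathsf N(\nabla_xg^0)-\e\nabla H_0(\nabla c)\cdot\nabla_xg^0|\le C\min(|\nabla g^0|,\beta|\nabla g^0|^2),
\]
and $\|\nabla g^0(\tau)\|_\sX\le C\tau^{-1/2}$. The difference $g^0-\cU_{0,\tau}g(0)$ has bounded gradient. So by \eqref{hyper}, for each $\tau>0$ the gradient $\nabla g^0(\tau)$ is locally bounded in some $L^r$ with $r>2$. Hence the displayed error tends to zero in $L^1$ in time, with values in $L^2(w^2\varrho^{-2})$. The energy estimate with this weight gives $g-g^0\to0$ locally in $L^2$, uniformly in time.

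3. Apply Proposition \ref{p:ideal} to $g(0)$, obtaining $a,\ell,a',\tau'$. Let $F'$ be the descendant with translation $(-\beta a',a)$, time shift $T-\beta\tau'$ and linear function $\beta\ell$. Put $g'=(F'(0)-c(0))/\beta$. By Taylor's formula for $c$, Step 2, and the bounds on $\nabla g$ and $q_g$,
\[
g'-\big(g^0(\cdot+a,T)-z\big)\to0\qquad\text{locally in }L^2 .
\]
Moreover $g$ is the sum of a function as in Lemma \ref{l:tail}, a function bounded by $C$, and a term $O(\beta)$ in $\sX$. So outside a large ball, independent of $\beta$, the norm of $g'$ is at most $C_*/50$.

By Lemma \ref{l:avg} and Proposition \ref{p:ideal} we get $\|g'\|_\sX\le C_*/2$ for small $\kappa'$ and $\beta$. The other two seminorms are continuous under local convergence of sequences bounded in $\sX$. Thus $g'\in\cB(\theta_2)$. The bound on $F'(\tau)$ follows from Step 1.
\end{proof}

\section{Singular minimal sets}\label{s:sets}

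From now on we rescale $y$ so that $\Delta_x+\nu^2\Delta_y$ becomes $\Delta$, and keep the notation of Theorem \ref{t:par}. The weight then satisfies $|\nabla\log w|\le1$. The remaining parameters are chosen in the order
\[
\rho_*,\quad R_1,\quad m,\quad R_2,\quad A,\quad \delta .
\]

\subsection{An elliptic equation on the cone}

Let $\chi$ be a radial cutoff equal to $1$ on the unit ball, and put
\[
L(q,p)=\tfrac12q^2+L_1(q,p),\qquad L_1(q,p)=\chi\big((q,p)/R_1\big)\int_0^qH(q',p)\,dq' .
\]
For large $R_1$ we have $|\partial^2_qL_1|\le2\e$. With $C$ independent of $R_1$, we also have
\begin{equation}\label{cut}
|\partial_qL_1|\le C,\qquad |\partial_qL_1-H|\le C(|q|+|p|)/R_1 .
\end{equation}
For $f(\omega,\rho,X)$, with $L$ evaluated at $(f_\rho,\nabla f)$, consider the equation
\begin{equation}\label{ell}
\frac1M\big(\partial_\rho L_q+\dv L_p\big)+\frac{L_q}\rho+\Delta f+\frac{(\cD+\mu)f}{\rho^2}=0 .
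\end{equation}
It is elliptic for large $m$. We always relate $f$ and $F$ by
\[
f(\omega,\rho,X)=\rho\,F(\omega,X/\rho,-\log\rho),
\]
so that $f_\rho=q_F$. Given $\rho_*\in(1,2)$, we shall use the condition
\begin{equation}\label{G2}
\dist_\sX(F(0),\cG)\le\kappa,\qquad \|F(\tau)\|_\sX\le C_0+1\quad\text{for }-\log\rho_*<\tau\le0 .
\end{equation}

\begin{proposition}\label{p:ell}
Fix $\rho_*$, then $R_1$ large, then $m$ large. Let $f$ solve \eqref{ell} for $0<\rho<\rho_*$. Assume \eqref{G2} and $\sup\rho^2\jb{X}^{-4}|f|<\infty$. Then $F$ satisfies the assumptions of Theorem \ref{t:par}. On each compact set, $|f|$ is bounded by a constant independent of $f$.
\end{proposition}

\begin{proof}
Write $q=f_\rho$ and $\|\cdot\|=\|\cdot\|_\sX$. The growth assumption and interior estimates justify the integrations by parts below; the value of the supremum is not used. We write $C$ for constants independent of $R_1$ and $m$, and $C'$ for constants independent of $m$. In Steps 1 and 2, every term with a constant $C'$ carries a factor $1/M$.

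1. Multiply \eqref{ell} by $fw^2\rho^{20}\zeta^2$, where $\zeta(\rho)$ equals $1$ for $\rho\le1$ and vanishes near $\rho_*$. The term $q/\rho$ produces $-\frac{19}2\rho^{18}\|f\|^2$. For $\rho\le1$ this absorbs all terms of order zero, and for $\rho>1$ we use \eqref{G2}. Thus
\[
\int\zeta^2\rho^{18}\Big(\|f\|^2+\|(-\cD)^{1/2}f\|^2+\rho^2\|\nabla f\|^2+\frac{\rho^2}M\|q\|^2\Big)d\rho\le C .
\]
The local maximum estimate now gives the last assertion.

2. In the remaining steps $\zeta$ denotes cutoffs with successively smaller compact supports in $(0,\rho_*)$, all equal to $1$ on $[e^{-T-1},1]$. Multiply \eqref{ell} by $qw^2\zeta^2$. Use $qL_q\ge\frac12q^2-C$ and the identity
\[
q\,(\partial_\rho L_q+\dv L_p)=\partial_\rho(qL_q-L)+\dv(qL_p).
\]
After integration by parts, Step 1 controls all other terms, and we get $\int\zeta^2\|q\|^2d\rho\le C$.

3. Multiply \eqref{ell} by $\zeta^2\dv(w^2\nabla f)$, and then by $w^2\partial_\rho(\zeta^2q)$. In both cases the leading terms have the same sign, since $L_{qq}\ge\frac12$ and $|D^2L|\le C'$. In the first case $L_q/\rho$ is bounded by Step 2. In the second we use $L_qq_\rho=\partial_\rho L-L_p\cdot\nabla q$. We obtain
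\[
\int\zeta^2\Big(\|D_X^2f\|^2+\|\nabla q\|^2+\frac1M\|q_\rho\|^2\Big)d\rho\le C' .
\]
So the first term of \eqref{ell} has norm at most $C'M^{-1/2}$. The remaining terms, multiplied by $\rho$, equal $-F_\tau+\cA F+\partial_qL_1(q_F,\nabla F)$. By \eqref{cut}, the residual in Theorem \ref{t:par} is at most $C/R_1+C'M^{-1/2}\le\kappa$.
\end{proof}

\subsection{The norm}

Let $N=2m+K$. For $Z=(z_1,z_2,Y)\in\R^m\times\R^m\times\R^K$ put
\[
\rho^2=|z_1|^2+|z_2|^2,\qquad s=\frac{|z_1|^2-|z_2|^2}{2\rho},\qquad \omega_i=\frac{z_i}{\sqrt2|z_i|},\qquad X=\sqrt{M/\mu}\;Y .
\]
The set $\{s=0\}$ is the cylinder over the Simons cone. To first order $s$ is the signed distance from it. For $\xi=(\xi_1,\xi_2,\xi_Y)$ let
\[
\mathsf q=\frac{|\xi_2|^2-|\xi_1|^2}{2|\xi|^2},\qquad \mathsf p=\sqrt{\mu/M}\,\frac{\xi_Y}{|\xi|},
\]
and define
\[
\phi_0(\xi)=|\xi|\Big(1-\frac\e{2\mu}\mathsf q^2\Big),\qquad \phi_\delta(\xi)=\phi_0(\xi)+\frac{\delta^2}\mu|\xi|\,L_1\Big(\frac{\mathsf q}\delta,\frac{\mathsf p}\delta\Big).
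\]
The function $\phi_\delta$ is smooth for $\xi\ne0$, and it is even because $L_1$ is even in $p$. Moreover
\[
\|\phi_\delta-1\|_{C^2(S^{N-1})}\le C\e+C'M^{-1/2}+C'\delta
\]
with an absolute constant $C$. So $\phi_\delta$ is an elliptic norm, as close to the Euclidean norm as Theorem \ref{t:main} requires. We shall take $\phi=\phi_\delta$ with small $\delta$.

Let $D=\{\rho<\rho_*,\ |X|<1/\delta\}$. We call an integrand $\psi$ \emph{admissible} if $\|\psi-\phi_\delta\|_{C^3(D\times S^{N-1})}\le\delta^3$.

On a graph $\{s=\delta f(\omega,\rho,X)\}$ the normal has $\mathsf q=\delta f_\rho+O(\delta^2)$ and $\mathsf p=-\delta\nabla f+O(\delta^2)$. The cone is minimal, and the squared length of its second fundamental form is $M/\rho^2$. Hence, up to a constant factor and boundary terms, the coefficient of $\delta^2$ in the $\psi$-area of the graph is
\begin{equation}\label{energy}
\int\Big(\frac{L(f_\rho,\nabla f)}M+\frac12|\nabla f|^2+\frac\mu{2\rho^2}\Big(\frac{|\nabla_\Sigma f|^2}M-f^2\Big)\Big)\rho^M\,d\omega\,d\rho\,dX .
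\end{equation}
The Euler--Lagrange equation of \eqref{energy} is \eqref{ell}.

\begin{lemma}\label{l:bar}
Let $\Phi=(1+|X|^2/R_2^2)^2$ and $v=\rho^2s/\Phi$. If $m$, $R_2$ and $A$ are large and $\delta$ is small, then $\dv\psi_\xi(Z,\nabla v)>0$ on $\overline D\cap\{v\ge A\delta\}$ for every admissible $\psi$.
\end{lemma}

\begin{proof}
Let $t=2s/\rho\in[-1,1]$. We have $\nabla\phi_0(\nabla(\rho^2s))=\rho^{-1}(\alpha(t)z_1,-\alpha(-t)z_2,0)$, where $\alpha$ does not depend on $m$ and
\[
\alpha(t)=\frac{2+t}{\sqrt{4+5t^2}}+O(\e)\qquad\text{in }C^2 .
\]
The divergence of this field is $\rho^{-1}\big(m(\alpha(t)-\alpha(-t))+O(t)\big)$. For $t>0$ and large $m$ it is at least $2t/\rho$.

The quantity $\rho\dv\nabla\phi_0(\nabla v)$ is a smooth function of $t$, $\rho\nabla\log\Phi$ and $\rho^2D^2\log\Phi$, and it is odd in $t$. So for large $R_2$ it is at least $t$ when $t>0$.

A direct computation gives $|\mathsf q(\nabla v)|\ge t/C$. On $\{v\ge A\delta\}$ we have $t\ge A\delta/4$. For large $A$, therefore, $\phi_\delta=\phi_0$ near these normals. The passage to $\psi$ costs only $O(\delta^3/\rho)$.
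\end{proof}

\subsection{Reproduction at smaller scales}

For an open set $E$ define its height by
\[
f_E(\omega,\rho,X)=\delta^{-1}\Big(\big|\{s\in(-\tfrac\rho2,\tfrac\rho2):(\omega,\rho,s,X)\in E\}\big|-\tfrac\rho2\Big)
\]
for $|X|<1/\delta$, and put $f_E=0$ otherwise. Consider the condition
\begin{equation}\label{G1}
\{v<-A\delta\}\subset E\subset\{v\le A\delta\}\qquad\text{in }D\cap\{\rho\ge1\}.
\end{equation}
Suppose that $E$ is minimal in $D$ for an admissible integrand. Then \eqref{G1} holds in all of $D$, by Lemmas \ref{l:comp}(a) and \ref{l:bar}, applied to $E$ and symmetrically to its complement. Indeed, $\{|v|\ge A\delta,\ \rho\le1\}$ is a compact subset of $D$.

\begin{definition}
A set $E$ which is minimal in $D$ for an admissible integrand is \emph{good} if it satisfies \eqref{G1} and its height satisfies \eqref{G2}. It is \emph{stably good} if it is minimal in a neighbourhood of $\overline D$, and these two conditions hold for every open set which differs from $E$ in $D$ only within distance $\delta^2$ of $\partial E$.
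\end{definition}

\begin{proposition}\label{p:step}
Fix $A$ large. Let $\delta_n\to0$, and let $E_n$ be minimal in $D$ for admissible integrands and satisfy \eqref{G1}, with $\delta=\delta_n$. Along a subsequence, $f_{E_n}$ converges locally uniformly to a solution $f$ of \eqref{ell}. If $f$ satisfies \eqref{G2}, then there are $r\le e^{1-T}$ and a bounded sequence $Z_n$ such that $r^{-1}E_n-Z_n$ is stably good for large $n$. The bound on $Z_n$ does not depend on the sequence.
\end{proposition}

\begin{proof}
1. By \eqref{G1} and Theorem \ref{t:reg}(b), over each compact subset of $\{s=0,\ 0<\rho<\rho_*\}$ the boundary $\partial E_n$ is eventually a graph $\{s=\delta_nf_n\}$ of small slope. Here $f_n=f_{E_n}$ and $|f_n|\le A\rho^{-2}\Phi$.

In local coordinates $u$ on the cylinder, $f_n$ is a critical point of a Lagrangian $L^n(u,f,P)$, namely the $\psi$-area element divided by $\delta_n^2$. For bounded $f$ and $\delta_n|P|\le1$, uniformly in $n$, the matrix $L^n_{PP}$ is bounded and positive definite, and
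\[
|L^n_P|+|L^n_{Pu}|+|L^n_f|\le C(1+|P|),\qquad |L^n_{Pf}|\le C .
\]
The interior estimates for quasilinear divergence form equations \cite[Chapter 4]{LU} give uniform local $C^{1,\alpha}$ bounds on $f_n$. By the expansion \eqref{energy}, a subsequential limit $f$ solves \eqref{ell}.

2. Assume \eqref{G2}. Proposition \ref{p:ell} and Theorem \ref{t:par} give a descendant $F'$. With $r=e^{-T'}$ it corresponds to
\[
f'(\omega,\rho,X)=r^{-1}f(\omega,r\rho,r(X+a))-\ell(\omega).
\]
Write $\ell(\omega)=b\cdot(\omega_1,-\omega_2)$, and note that $(\omega_1,-\omega_2)$ is the normal to the cone. Let $Z_n=(\delta_nb,\sqrt{\mu/M}\,a)$ and $E_n'=r^{-1}E_n-Z_n$. This set is minimal in a neighbourhood of $\overline D$. Its integrand is admissible, because $\phi_\delta$ does not depend on the point and $r<1$.

Let $\tilde E_n$ differ from $E_n'$ only within distance $\delta_n^2$ of $\partial E_n'$. On $\{1\le\rho\le\rho_*\}$, locally uniformly in $X$, the boundary of $\tilde E_n$ lies in $\{|s-\delta_nf'|\le o(\delta_n)\}$.

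3. We check \eqref{G1} for $\tilde E_n$. Since $r<\frac14$ and $\Phi$ has degree $4$, there is $R_3$, independent of $A$, such that
\[
\Phi(r(X+a))\le\tfrac14r^3\Phi(X)\qquad\text{for }|X|\ge R_3 .
\]
The translation by $\delta_nb$ changes $\rho^2s$ by at most $C\delta_n$, with $C$ independent of $A$. So for large $A$, a point with $|X|\ge R_3$ and $|v|\ge A\delta_n$ comes, together with its $\delta_n^2$-neighbourhood, from points at which $|v|>A\delta_n$ and $v$ has the same sign. There we use \eqref{G1} for $E_n$. For $|X|\le R_3$, Proposition \ref{p:ell} bounds $f'$ independently of $A$, and \eqref{G1} follows from Step 2 if $A$ is large.

4. By \eqref{G1}, the heights of $\tilde E_n$ are dominated by $A\Phi\in\sX$ for $1\le\rho<\rho_*$. So they converge to $f'$ in $\sX$, uniformly in these $\rho$. As $F'(0)\in\cG$ and $\|F'(\tau)\|_\sX\le C_0$, condition \eqref{G2} holds for large $n$.
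\end{proof}

It remains to start the process. This is where $\rho_*$ is chosen.

\begin{proposition}\label{p:start}
If $\rho_*$ is close enough to $1$, independently of $R_1$, $m$, $R_2$ and $A$, then stably good sets exist for a sequence $\delta\to0$.
\end{proposition}

\begin{proof}
Let $E_\delta$ minimize the $\phi_\delta$-perimeter among the sets equal to $\{s<\delta F_0(X)\}$ outside $D$. For large $A$, Lemmas \ref{l:comp}(b) and \ref{l:bar} give \eqref{G1} in all of $D$. Let $f$ be a limit of the heights.

Put $\Psi=(1+|X|^2/R_4^2)^2$, with $R_4$ large depending only on $K$. For $\varsigma\ge0$ let
\[
f^\varsigma=F_0+B'(\rho^{-2}-\rho_*^{-2})\Psi+\varsigma\rho^{-3}\Psi^2 .
\]
The operator $\mathcal J=\rho^{-1}\partial_\rho+\Delta+\mu\rho^{-2}$ satisfies, for $\rho\le2$,
\[
\mathcal J(\rho^{-2}\Psi)\le-\tfrac12\rho^{-4}\Psi,\qquad \mathcal J\Psi\ge0,\qquad \mathcal J(\rho^{-3}\Psi^2)\le-\rho^{-5}\Psi^2 .
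\]
By \eqref{cut} we can fix $B'$, independent of $\rho_*$, $R_1$ and $m$, so that for large $m$ each $f^\varsigma$ is a strict supersolution of \eqref{ell}.

The equation $s=\delta f^\varsigma$ defines $\varsigma$ as a function of $Z$. Fix $\varsigma_0>0$. By \eqref{G1}, on $E_\delta\cap D\cap\{\varsigma>\varsigma_0\}$ the quantities $1/\rho$, $X$ and $\varsigma$ are bounded independently of $\delta$. For small $\delta$ we therefore have $\dv\nabla\phi_\delta(\nabla\varsigma)>0$ there, and this set is null by Lemma \ref{l:comp}(b). Letting $\delta\to0$ and $\varsigma_0\to0$, and arguing in the same way from below, we get
\[
|f-F_0|\le B'(\rho^{-2}-\rho_*^{-2})\Psi .
\]
Since $F_0\in\cG$, this implies \eqref{G2} when $\rho_*$ is close to $1$. Now apply Proposition \ref{p:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
1. For all small $\delta$, every good set $E$ has a stably good image $r^{-1}E-Z$ with $r\le e^{1-T}$ and $|Z|\le C$. Otherwise there would be a sequence of counterexamples with $\delta_n\to0$. Condition \eqref{G2} passes to the limit of their heights by dominated convergence, and this contradicts Proposition \ref{p:step}. We fix such a $\delta$ for which a good set exists, and put $\phi=\phi_\delta$.

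2. Every good set has a singular point in $D$. Indeed, iterating Step 1 we find $r_n\to0$ and points $Z_n\to Z_\infty\in D$, with $|Z_n-Z_\infty|\le Cr_n$, such that all the sets $(E-Z_n)/r_n$ are good. If $Z_\infty$ were not a singular point of $\partial E$, a subsequence of these sets would converge to a half-space, to $\emptyset$ or to $\R^N$. None of these satisfies \eqref{G1}, because the open sets $D\cap\{v>A\delta\}$ and $D\cap\{v<-A\delta\}$ are nonempty and centrally symmetric.

3. Take a $\phi$-minimal good set from Proposition \ref{p:start} and dilate it about its point $Z_\infty$. We obtain a set $E_*$ which is $\phi$-minimal in $B_2$, and we may arrange that $\mathcal H^{N-1}(\partial E_*\cap\partial B_1)=0$. There are $Z_0$ and $r_0<1$ such that $Z_0+r_0\overline D\subset B_{1/2}$ and $(E_*-Z_0)/r_0$ is stably good.

Let $\psi$ and $E$ be as in the theorem. If $\e_1$ is small, the rescaled integrand is admissible. By the density estimates, in $B_{1/2}$ the set $E$ differs from $E_*$ only within distance $r_0\delta^2$ of $\partial E_*$. So $(E-Z_0)/r_0$ is good, and Step 2 applies.
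\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lgp}]
1. We first show that $E_*$ is the only minimizer of $P_\phi$ among the sets equal to $E_*$ outside $B_1$. Let $E'$ be any minimizer. Then $E'\cap E_*$ and $E'\cup E_*$ are minimal in $B_2$. By the classical strong maximum principle, their boundaries agree near every common regular point. Hence, off a closed $\mathcal H^{N-2}$-null set, the boundary of the region between them is a bounded smooth $\phi$-stationary hypersurface. Take its first variation along the position field; the null set can be cut off thanks to the density estimates. We find that $N-1$ times its $\phi$-area is zero. So $E'=E_*$.

2. Let $f_*$ be the trace of $\chi_{E_*}$ on $\partial B_1$. Suppose that $f_n\to f_*$ in $L^1$, that $\psi_n\to\phi$, and that $u_n$ are corresponding solutions of \eqref{lgp}. Extend $u_n$ by $\chi_{E_*}$. Comparison with $\chi_{E_*}$ plus a $W^{1,1}$-small extension of $f_n-f_*$ shows that $u_n$ is bounded in $BV$, and that every limit minimizes the $\phi$-variation among the functions equal to $\chi_{E_*}$ outside $B_1$. By the co-area formula and Step 1, $u_n\to\chi_{E_*}$ in $L^1$.

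So if $\mathcal O$ is a small ball around $f_*$ and $\e_2\le\e_1$ is small, every solution satisfies $\|u-\chi_{E_*}\|_{L^1(B_1)}\le\e_1/3$. For $t\in[\frac13,\frac23]$ the set $\{u>t\}$ then differs from $E_*$ in $B_1$ by measure at most $\e_1$. It is $\psi$-minimal by \cite[Theorem 2.4]{JMN}, and Theorem \ref{t:main} applies.
\end{proof}

\begin{thebibliography}{CMSW}

\bibitem[BDG]{BDG} E. Bombieri, E. De Giorgi, E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).

\bibitem[BD]{BD} C. Bonatti, L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem[CMS]{CMS} O. Chodosh, C. Mantoulidis, F. Schulze, \emph{Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, arXiv:2302.02253.

\bibitem[CMSW]{CMSW} O. Chodosh, C. Mantoulidis, F. Schulze, Z. Wang, \emph{Generic regularity for minimizing hypersurfaces in dimension 11}, arXiv:2506.12852.

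\bibitem[CL]{CL} M. G. Crandall, P.-L. Lions, \emph{Viscosity solutions of Hamilton--Jacobi equations}, Trans. Amer. Math. Soc. 277 (1983).

\bibitem[DP]{DP} G. De Philippis, E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009).

\bibitem[Eva]{Eva} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).

\bibitem[Fig]{Fig} A. Figalli, \emph{Regularity of codimension-1 minimizing currents under minimal assumptions on the integrand}, J. Differential Geom. 106 (2017).

\bibitem[Fri]{Fri} A. Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958).

\bibitem[Gor]{Gor} W. G\'orny, \emph{Planar least gradient problem: existence, regularity and anisotropic case}, arXiv:1608.02617.

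\bibitem[HS]{HS} R. Hardt, L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem[JMN]{JMN} R. L. Jerrard, A. Moradifam, A. I. Nachman, \emph{Existence and uniqueness of minimizers of general least gradient problems}, J. Reine Angew. Math. 734 (2018); arXiv:1305.0535.

\bibitem[LU]{LU} O. A. Ladyzhenskaya, N. N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem[Liu1]{Liu1} Z. Liu, \emph{Homologically area-minimizing surfaces with non-smoothable singularities}, arXiv:2206.08315.

\bibitem[Liu2]{Liu2} Z. Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.

\bibitem[MY]{MY} C. Mooney, Y. Yang, \emph{The anisotropic Bernstein problem}, Invent. Math. 235 (2024).

\bibitem[Mor]{Mor} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. 289 (1991).

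\bibitem[MW]{MW} C. E. Mueller, F. B. Weissler, \emph{Hypercontractivity for the heat semigroup for ultraspherical polynomials and on the $n$-sphere}, J. Funct. Anal. 48 (1982).

\bibitem[Nel]{Nel} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973).

\bibitem[Per]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Pol]{Pol} P. Pol\'a\v cik, \emph{Complicated dynamics in scalar semilinear parabolic equations in higher space dimension}, J. Differential Equations 89 (1991).

\bibitem[SSA]{SSA} R. Schoen, L. Simon, F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977).

\bibitem[Sim]{Sim} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023).

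\bibitem[Sma]{Sma} N. Smale, \emph{Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds}, Comm. Anal. Geom. 1 (1993).

\bibitem[Sze]{Sze} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.

\bibitem[Whi]{Whi} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935).

\end{thebibliography}

\end{document}
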